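\documentclass[10pt]{amsart}

\usepackage{amsmath, amssymb, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\cc{\mathbb{C}}
\def\pp{\mathbb{P}}
\def\oo{\mathcal{O}}
\def\PP{\mathcal{P}}
\def\d{\mathrm{d}}

\numberwithin{equation}{section}

\begin{document}

\title[Degree growth of wandering curves]{Degree growth of wandering curves and the geometric Kawaguchi--Silverman conjecture for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that the push-forwards of a wandering curve under a dominant rational self-map of a complex projective surface grow at the rate of the first dynamical degree, unless the curve lies in a fiber of an invariant fibration. This settles the function field form of the Kawaguchi--Silverman conjecture for all surface maps defined over the field of constants, with no condition on the topological degree. Our main tool is an unconditional case of Vojta's inequality, for sequences of curves that converge to a b-divisor class of self-intersection zero.
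\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}

Let $X$ be a smooth projective surface with a very ample class $H$, and let $f \colon X \dashrightarrow X$ be a dominant rational map. The complexity of $f$ is measured by its first dynamical degree
\[ \lambda_1 = \lim_{n \to \infty} (f^{n*}H \cdot H)^{1/n} \]
and its topological degree $\lambda_2$. One always has $\lambda_2 \leq \lambda_1^2$. Suppose for a moment that $X$ and $f$ are defined over a number field. A conjecture of S.~Kawaguchi and J.~Silverman \cite{ks} \cite{si-dyn} predicts that a single orbit already sees all of $\lambda_1$: if $P$ is an algebraic point whose orbit is well-defined and Zariski dense, then its heights should satisfy
\begin{equation} \label{ksc} \lim_{n \to \infty} h_H(f^n(P))^{1/n} = \lambda_1 \, . \end{equation}

This paper is about the geometric form of the conjecture. From now on $X$ and $f$ are defined over $\cc$, and $P$ is a point with values in the function field of a complex curve. A non-constant point is then a parametrized curve in $X$, and its height is a degree. Arithmetic degrees over function fields were studied by Y.~Matsuzawa, K.~Sano and T.~Shibata in \cite{mss-ff}.

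To be precise, let $C \subset X$ be an irreducible curve. Put $C_0=C$, and let $C_{n+1}$ be the closure of the image under $f$ of the generic point of $C_n$. We call $C$ \emph{wandering} if all $C_n$ are curves and no two of them are equal. Let $\iota$ be the normalization map of $C$. We are interested in the integers
\[ d_n(C) = \deg \, (f^n \circ \iota)^*H = \deg(f^n \colon C \dashrightarrow C_n) \cdot (H \cdot C_n) \, . \]
For a very general hyperplane section these grow like $f^{n*}H \cdot H$. A special curve loses degree whenever $C_n$ passes through a point of indeterminacy of $f$, and nothing prevents this from happening for every $n$. The question is whether the losses can lower the exponential rate.

There is one evident way to obtain a lower rate. The map $(x,y) \mapsto (x^3,y^2)$ has $\lambda_1=3$, but for the wandering curve $x=2$ the numbers $d_n$ grow like $2^n$. Our main result says that, up to birational equivalence, a lower rate always comes from a fibration in this way.

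\begin{thm} \label{main} Let $f \colon X \dashrightarrow X$ be a dominant rational self-map of a smooth complex projective surface, and let $C \subset X$ be a wandering curve. Then $\lim d_n(C)^{1/n}$ exists, and one of the following holds.
\begin{itemize}
\item[(i)] The limit equals $\lambda_1$.
\item[(ii)] The limit equals $\lambda_2/\lambda_1 < \lambda_1$. There exist a dominant rational map $\pi \colon X \dashrightarrow B$ to a smooth projective curve, with irreducible general fiber, and a morphism $h \colon B \to B$ of degree $\lambda_1$, such that $\pi \circ f = h \circ \pi$ and such that $\pi$ is constant on $C$.
\end{itemize}
\end{thm}

In case (ii) the number $\lambda_1$ is an integer dividing $\lambda_2$. In the language of heights we obtain the following.

\begin{cor} \label{heights} Let $X$ and $f$ be as above, let $K$ be the function field of a complex curve, and let $P \in X(K)$ have a well-defined Zariski dense orbit. Then (\ref{ksc}) holds, unless some $f^n(P)$ is constant, or $\pi(P)$ is constant for an $f$-invariant fibration $\pi$ as in Theorem \ref{main}(ii).
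\end{cor}

We compare these statements with earlier work. For surjective \emph{morphisms} of surfaces, where there is no indeterminacy, the conjecture over number fields is proved in \cite{mss-surf}. For rational maps the strongest results come from recursive inequalities between the classes $f^{n*}H$, as developed by Matsuzawa and L.~Wang \cite{mw} and by J.~Xie \cite{xie}. On a surface this method leaves two possible rates of growth, namely $\lambda_1$ and $\lambda_2/\lambda_1$. It therefore gives (\ref{ksc}) when $\lambda_2<\lambda_1$, for instance for birational maps, and when $\lambda_2=\lambda_1^2$. It applies to curves as well, and we recall it in Section \ref{sec:reduction}. The remaining range is
\begin{equation} \label{range} \lambda_1 \leq \lambda_2 < \lambda_1^2 \, . \end{equation}
As far as we know, only maps of special shape have been treated in this range, also in the geometric setting. For example, the maps $(t,z) \mapsto (t,g_t(z))$ with $\deg g_t \geq 2$ satisfy (\ref{range}), and for these the question is answered by the theorems of R.~Benedetto \cite{be} and M.~Baker \cite{ba} on points of canonical height zero. The new content of Theorem \ref{main} is that it covers every map in the range (\ref{range}).

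It is a familiar principle that Vojta's conjecture on blow-ups controls cancellation of the kind that occurs at points of indeterminacy, see \cite{si-gcd}. For curves $\Gamma$ of bounded genus on a surface $Y$, the conjecture predicts that $K_Y \cdot \Gamma \leq o(\deg \Gamma)$ as $\deg \Gamma \to \infty$. We prove the case of this prediction that we need. A \emph{model} of $X$ is a smooth projective surface with a birational morphism to $X$. We write $\deg \Gamma = H \cdot \Gamma$.

\begin{thm} \label{vojta} Let $\Gamma_n \subset X$ be pairwise distinct irreducible curves with $\deg \Gamma_n \to \infty$, whose geometric genus is $o(\deg \Gamma_n)$. Assume that on each model $Y$ the numerical classes of the strict transforms of the $\Gamma_n$, divided by $\deg \Gamma_n$, converge to a class $\theta_Y$. Assume that $\inf_Y \theta_Y^2=0$. Then the inequality
\[ \theta_Y \cdot K_Y \leq 0 \]
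holds on every model $Y$.
\end{thm}

Note that $\theta_Y^2$ may be positive on each single model. The hypothesis only concerns the self-intersection of the b-divisor class $\theta=(\theta_Y)_Y$, which is a limit over all models. The proof follows F.~Bogomolov's method of symmetric differentials \cite{bo} \cite{des}. We twist the cotangent bundle by a large multiple of $\theta$, in the way that P.~Vojta \cite{vo} twists by a multiple of a fiber. Limit classes of curves on blow-ups also play a central role in M.~McQuillan's work \cite{mcq}. The point to observe is that the cotangent bundle and the class $\theta$ can be taken from two different models.

We outline how Theorem \ref{main} follows. Assume that $\lambda_2<\lambda_1^2$. By a theorem of S.~Boucksom, C.~Favre and M.~Jonsson \cite{bfj} there is a nef b-divisor class $\theta$ with $f^*\theta=\lambda_1\theta$ and $\theta^2=0$. If $d_n(C)$ grows too slowly, then the $C_n$ converge to $\theta$, they have $\theta$-degree zero, and $\lambda_2 \geq \lambda_1$. If $\deg C_n$ is bounded we find a fibration. If not, Theorem \ref{vojta} applies, and we count the exceptional divisors of positive $\theta$-degree in two ways. Logarithmic forms with poles along the $C_n$ show that there are infinitely many of them. The action of $f$ shows that there are only finitely many.

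Our arguments use that $f$ is defined over the field of constants, and they say nothing about number fields. Neither do they separate the two factors of $d_n(C)$. The growth of the single factor $H \cdot C_n$ is the subject of recent work by S.~Saleh and J.~W.~Yap \cite{sy}. \\

Section \ref{sec:bdiv} collects what we need about b-divisor classes, and Section \ref{sec:vojta} contains the proof of Theorem \ref{vojta}. The first count of exceptional divisors is made in Section \ref{sec:null}. These three sections involve no dynamics. In Section \ref{sec:invariant} we introduce the invariant class of $f$, and in Section \ref{sec:finite} we make the second count. Section \ref{sec:reduction} reduces Theorem \ref{main} to the case that the $C_n$ converge to the invariant class, and Section \ref{sec:proof} finishes the proof. In Section \ref{sec:rec} we spell out the result for rational recurrences of order two.

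\section{b-divisor classes on surfaces} \label{sec:bdiv}

We refer to \cite[Section~1]{bfj} for the generalities in this section. The models of $X$ form a directed set. For a model $Y$ let $N(Y)$ be the space of $\rr$-divisors on $Y$ modulo numerical equivalence. A \emph{b-class} is a tuple $\alpha=(\alpha_Y)_Y$ with $\alpha_Y \in N(Y)$ that is compatible with push-forward. We give the space of b-classes the product topology.

A class $\beta \in N(Y)$ defines a b-class by pullback to the models above $Y$. Such b-classes are called \emph{Cartier}. In particular we view $H$, $K_Y$ and each $\alpha_Y$ as Cartier b-classes. For $\beta \in N(Y)$ and an arbitrary b-class $\alpha$ we put $\alpha \cdot \beta = \alpha_Y \cdot \beta$. This pairing is continuous in $\alpha$.

Let $\PP(Y)$ be the set of points of $Y$, infinitely near points included. It is a subset of $\PP(X)$, whose complement is the finite set of points that are blown up in $Y$. For $q \in \PP(X)$ let $e_q$ be the total transform of the exceptional curve of $q$, and put $m_q(\alpha)=\alpha \cdot e_q$. Then
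\begin{equation} \label{expansion} \alpha_Y = \alpha_X - \sum_{q \notin \PP(Y)} m_q(\alpha)\, e_q \, , \qquad K_Y = K_X + \sum_{q \notin \PP(Y)} e_q \, . \end{equation}
The b-classes with $\sum_q m_q(\alpha)^2<\infty$ form a Hilbert space $L^2$. It carries the continuous intersection form
\[ \alpha \cdot \beta = \lim_Y \alpha_Y \cdot \beta_Y = \alpha_X \cdot \beta_X - \sum_q m_q(\alpha) m_q(\beta) \, , \]
and its norm is given by $\|\alpha\|^2 = 2(\alpha \cdot H)^2/H^2 - \alpha^2$. For $\alpha \in L^2$ we have $\alpha_Y \to \alpha$ in norm.

A b-class $\theta$ is \emph{nef} if all $\theta_Y$ are nef. In that case $m_q(\theta) \geq 0$ for all $q$, the class $\theta$ lies in $L^2$, and $\theta^2=\inf_Y \theta_Y^2 \geq 0$. The nef b-classes with $\theta \cdot H=1$ form a bounded subset of $L^2$. By the Hodge index theorem, two non-zero nef b-classes have non-negative intersection, and the intersection vanishes only if they are proportional and have self-intersection zero.

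A \emph{prime divisor over $X$} is an irreducible curve on some model, identified with its strict transforms. It either \emph{appears on} a given model $Y$ as a curve, or it is \emph{exceptional over} $Y$. It defines a b-class $[E]=(E_Y)_Y$, where $E_Y$ is the class of this curve in the first case and is zero in the second. If $E$ appears on $Y$ and $q \in \PP(Y)$, then $m_q([E])$ is the multiplicity at $q$ of the strict transform of $E$.

\begin{lem} \label{cluster} Let $\Gamma_n \subset X$ be pairwise distinct irreducible curves. The b-classes $[\Gamma_n]/\deg \Gamma_n$ lie in a compact set. Each cluster point $\eta$ of this sequence is nef and satisfies $\eta \cdot H=1$.
\end{lem}
\begin{proof} The effective classes of degree one are bounded in $N(X)$, and we have $0 \leq m_q([\Gamma_n]) \leq \deg \Gamma_n$ because $H$ is very ample. This gives compactness, by (\ref{expansion}). A given irreducible curve on a model has non-negative intersection with all the $[\Gamma_n]$ except at most one. This gives nefness.
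\end{proof}

Let $\theta$ be a nef b-class. The blow-up of a point $q$ lowers the non-negative number $\theta \cdot E_Y$ by $m_q(\theta)m_q([E])$. Thus the following makes sense, although $[E]$ does not lie in $L^2$.

\begin{definition} The \emph{$\theta$-degree} of $E$ is the number $\theta \cdot [E] = \inf_Y \theta \cdot E_Y \geq 0$, where $Y$ runs through the models on which $E$ appears. We call $E$ \emph{null} if $\theta \cdot [E]=0$.
\end{definition}

Whenever $E$ appears on $Y$ we have
\begin{equation} \label{tail} \theta \cdot E_Y = \theta \cdot [E] + \sum_{q \in \PP(Y)} m_q(\theta)\, m_q([E]) \, . \end{equation}
Next we put
\[ \tau(Y) = \sum_{q \in \PP(Y)} m_q(\theta) \, , \qquad \kappa(\theta) = \sup_Y \, \theta \cdot K_Y \, . \]
Both may be infinite. By (\ref{expansion}) we have $\kappa(\theta)=\theta \cdot K_Y + \tau(Y)$ for every $Y$. Hence, if $\kappa(\theta)$ is finite, then $\tau(Y)$ is finite and decreases to zero along the set of models.

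For $E$ exceptional over $X$ let $k(E) \geq 1$ be its coefficient in the relative canonical divisor $K_{Y/X}$, for any model $Y$ on which $E$ appears. Intersecting relative canonical divisors with $\theta$ and passing to the limit, we obtain
\begin{equation} \label{summable} \sum_{E \text{ exceptional over } X} k(E) \; \theta \cdot [E] \leq \tau(X) \, , \qquad \sum_{E \text{ exceptional over } Y} \theta \cdot [E] \leq \tau(Y) \, . \end{equation}
We will bound $k(E)$ from below by the following standard estimate.

\begin{lem} \label{izumi} Let $E$ be exceptional over $X$ and let $Y$ be a model on which $E$ appears. Let $M \in N(Y)$ be nef and let $t \geq 0$ be such that $M-tE_Y$ is pseudo-effective. Then $t \leq k(E) \, (M \cdot H)$.
\end{lem}
\begin{proof} By (\ref{expansion}) the class $M_X - M$ is effective on $Y$. Hence for $\epsilon>0$ the class $M_X+\epsilon H - tE_Y$ is big, and there is an effective $\rr$-divisor $D'$ on $Y$ of class $M_X+\epsilon H$ in which $E$ has coefficient at least $t$. As $D'$ is orthogonal to all exceptional curves, it is the pullback of an effective $\rr$-divisor $D$ on $X$. The exceptional part of this pullback is a combination of the divisors $e_q$ whose coefficients are the multiplicities of $D$. These are at most $D \cdot H$. As $\sum e_q = K_{Y/X}$ we find $t \leq k(E) (D \cdot H)$. Now let $\epsilon \to 0$.
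\end{proof}

\section{Proof of Theorem \ref{vojta}} \label{sec:vojta}

We use the following theorem of J.-P.~Jouanolou \cite{jo}, see also \cite{gh}: a foliation on a smooth complex projective surface that has infinitely many invariant irreducible curves has a non-constant rational first integral. The invariant curves are then components of members of a pencil, and so have bounded degree.

The b-class $\theta=(\theta_Y)_Y$ in Theorem \ref{vojta} is nef with $\theta \cdot H=1$, by Lemma \ref{cluster}. Assume that $\theta \cdot K_Y>0$ on some model $Y$. We fix this model, and put $t = \frac{1}{4}\, \theta \cdot K_Y$. For a real number $x>0$ and a model $\varphi \colon Y' \to Y$ we consider the vector bundle and the class
\[ V = \varphi^*\Omega^1_Y \, , \qquad L = x\,\theta_{Y'} - tH \]
on $Y'$. Put
\[ s(L) = K_Y^2 - c_2(Y) + 3\,K_Y \cdot L + 3\,L^2 \, . \]
As $\theta_{Y'}^2 \geq 0$ we have
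\[ s(L) \geq 3x\,(\theta \cdot K_Y - 2t) + c = 6tx + c \, , \]
where $c$ depends neither on $x$ nor on $Y'$. Let $A$ be a divisor on $Y$ such that $\Omega^1_Y(A)$ is globally generated.

We first choose $x$ so large that $6tx+c>0$ and $x - tH^2 > A \cdot H$. Next, using that $\theta^2=0$, we choose $Y'$ such that $x\,\theta_{Y'}^2<t$. We then have
\begin{equation} \label{three} s(L)>0 \, , \qquad (A-L) \cdot H<0 \, , \qquad \theta \cdot L<0 \, . \end{equation}
These conditions are open in $L \in N(Y')$, so we may replace $L$ by a $\qq$-divisor that satisfies them.

For $m$ sufficiently divisible, the Riemann--Roch theorem gives
\[ \chi\big(Y',\Sym^m V \otimes \oo(mL)\big) = \frac{m^3}{6}\, s(L) + O(m^2) \, . \]
The second cohomology group is dual to the space of sections of the vector bundle $\Sym^m V^\vee \otimes \oo(K_{Y'}-mL)$. By the choice of $A$ this bundle embeds in a direct sum of copies of $\oo(K_{Y'}+m(A-L))$. For large $m$ the latter line bundle has negative intersection with the nef class $H$, and so has no sections. We conclude that for some $m>0$ there is a non-zero section
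\[ \sigma \in H^0\big(Y',\Sym^m V \otimes \oo(mL)\big) \subset H^0\big(Y',\Sym^m \Omega^1_{Y'} \otimes \oo(mL)\big) \, . \]

Let $g_n$ be the geometric genus of $\Gamma_n$. The pullback of $\sigma$ to the normalization of $\Gamma_n$ is a section of a line bundle of degree
\[ m\,(2g_n-2 + [\Gamma_n] \cdot L) = m \deg \Gamma_n \cdot (\theta \cdot L + o(1)) \, . \]
By (\ref{three}) this is negative for large $n$, so the pullback vanishes.

Let $\mathbf{P}$ be the bundle of tangent lines of $Y'$. The section $\sigma$ cuts out a divisor on $\mathbf{P}$, and we have just seen that this divisor contains the tangent lift of $\Gamma_n$ for all large $n$. Some irreducible component $Z$ contains infinitely many of these lifts. As the $\Gamma_n$ are distinct, $Z$ dominates $Y'$, and is generically finite over it. Let $\tilde{Z}$ be a resolution of $Z$. At a general point $(y,\ell)$ the map $\tilde{Z} \to Y'$ is \'etale, and pulling back the line $\ell$ defines a foliation on $\tilde{Z}$. All but finitely many of the lifts contained in $Z$ give invariant curves of this foliation. By Jouanolou's theorem they have bounded degree. This contradicts $\deg \Gamma_n \to \infty$, and Theorem \ref{vojta} is proved. \qed

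\section{Null curves and logarithmic forms} \label{sec:null}

The purpose of this section is to prove the following.

\begin{prop} \label{infinite} Let $\theta$ be a non-zero nef b-class with $\kappa(\theta) \leq 0$. Assume that $X$ contains null curves of arbitrarily large degree. Then $\kappa(\theta)=0$, and infinitely many prime divisors exceptional over $X$ have positive $\theta$-degree.
\end{prop}

We start with a lemma. Its proof is the classical argument of Darboux and Jouanolou, cf.\ \cite{gh}.

\begin{lem} \label{pencil} Let $\Gamma_1,\Gamma_2,\ldots$ be distinct irreducible curves on $X$ with $\deg \Gamma_n \to \infty$, and view them as curves on a model $Y$. Let $Y' \to Y$ be a log resolution of $\Gamma_1 \cup \ldots \cup \Gamma_r$ that is an isomorphism away from these curves, and let $D'$ be their reduced preimage. If $r$ is large enough, then $h^0(Y',K_{Y'}+D') \geq 2$.
\end{lem}
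\begin{proof} Put $W_r = H^0(Y',\Omega^1_{Y'}(\log D'))$. Viewed as spaces of rational $1$-forms, the $W_r$ do not depend on the resolutions, and they increase with $r$. Let $W$ be their union. All forms in $W$ are closed, by \cite[Corollaire~3.2.14]{de}.

By the residue sequence, every linear combination of the $\Gamma_i$ with trivial class in $H^2(Y,\cc)$ is the residue divisor on $Y$ of a form in $W$. As $H^2(Y,\cc)$ has finite dimension, all but finitely many $\Gamma_i$ carry a non-zero residue of some form in $W$. In particular $W$ has infinite dimension.

Products of two forms in $W_r$ are sections of $K_{Y'}+D'$. It therefore suffices to show that the products of two forms in $W$ span a space of dimension at least two. Assume that they do not.

Suppose first that $\omega_1 \wedge \omega_2 \neq 0$ for some $\omega_1,\omega_2 \in W$. Each $\omega \in W$ is a combination of $\omega_1$ and $\omega_2$ whose coefficients are ratios of such products, and hence are constant. This gives $\dim W=2$, which is absurd.

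Thus all products vanish. Choose $\omega_1,\omega_2 \in W$ linearly independent over $\cc$. Then $\omega_2 = u\, \omega_1$ with $u$ a non-constant rational function, and $\d u \wedge \omega_1=0$ as both forms are closed. It follows that $\d u \wedge \omega=0$ for all $\omega \in W$. Taking residues, we see that $u$ is constant on all but finitely many $\Gamma_i$. This contradicts $\deg \Gamma_n \to \infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{infinite}] Fix a model $Y$, and let $\sigma(Y)$ be the sum of the $\theta$-degrees of all prime divisors exceptional over $Y$. We apply Lemma \ref{pencil} to a sequence of null curves. Let $M$ be the moving part of the linear system $|K_{Y'}+D'|$. It is nef and non-zero.

Let $Y''$ be any model above $Y'$ and let $D''$ be the reduced preimage of $D'$. Then $K_{Y''}+D''$ is the sum of the pullback of $K_{Y'}+D'$ and an effective divisor. Hence
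\[ 0 \leq \theta \cdot M \leq \theta \cdot (K_{Y'}+D') \leq \theta \cdot (K_{Y''}+D'') \leq \kappa(\theta) + \theta \cdot D'' \, . \]
Each component of $D''$ is either null or exceptional over $Y$. As $D''$ has simple normal crossings, its strict transform has multiplicity at most two at each $q \in \PP(Y'')$. So (\ref{tail}) gives $\theta \cdot D'' \leq \sigma(Y)+2\tau(Y'')$. Passing to the limit over $Y''$ we find
\begin{equation} \label{key} 0 \leq \theta \cdot M \leq \kappa(\theta) + \sigma(Y) \, . \end{equation}
By (\ref{summable}) we have $\sigma(Y) \leq \tau(Y)$, and this is arbitrarily small for suitable $Y$. We conclude that $\kappa(\theta)=0$.

Assume that only finitely many divisors exceptional over $X$ have positive $\theta$-degree. Choose $Y$ such that they all appear on it. Then $\sigma(Y)=0$, and (\ref{key}) gives $\theta \cdot M=0$. By the Hodge index theorem $\theta$ is a positive multiple of the Cartier class $M$. Each null curve $\Gamma \subset X$ thus satisfies $M \cdot \Gamma_{Y'}=0$. A member of $|M|$ through a point of $\Gamma$ must then contain $\Gamma$, so that $\deg \Gamma \leq M \cdot H$. This is a contradiction.
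\end{proof}

\section{The invariant class} \label{sec:invariant}

Let $f \colon X \dashrightarrow X$ be dominant. We write
\[ \lambda = \lambda_1 \, , \qquad \mu = \lambda_2/\lambda_1 \, . \]
For each model $Y$ there is a model $Y'$ such that $f$ induces a morphism $g \colon Y' \to Y$. We call $g$ a \emph{lift} of $f$. The rules $f^*\beta=g^*\beta$ for $\beta \in N(Y)$ and $(f_*\alpha)_Y = g_*\alpha_{Y'}$ define a pullback of Cartier b-classes and a push-forward of b-classes, and $f_*\alpha \cdot \beta = \alpha \cdot f^*\beta$. Both operations preserve nefness and are compatible with iteration. By \cite[Section~2]{bfj} they induce bounded operators on $L^2$, with $f_*f^*=\lambda_2$.

\begin{thm} \label{eigen} (Boucksom, Favre and Jonsson, \cite[Theorem~3.5 and Corollary~3.6]{bfj}) Assume that $\lambda_2<\lambda^2$. There are nef b-classes $\theta$ and $\theta_*$ with $f^*\theta=\lambda \theta$, $f_*\theta_*=\lambda\theta_*$ and $\theta \cdot \theta_*=1$, such that for every $\alpha \in L^2$ one has
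\[ \lambda^{-n} f^{n*}\alpha \to (\alpha \cdot \theta_*)\, \theta \, , \qquad \lambda^{-n} f^n_*\alpha \to (\alpha \cdot \theta)\, \theta_* \]
in $L^2$ as $n \to \infty$.
\end{thm}

In this section and the next we assume that $\lambda_2<\lambda^2$. We scale the two classes so that $\theta \cdot H=1$, and we put $b=\theta_* \cdot H>0$. From $f_*f^*=\lambda_2$ we obtain $f_*\theta=\mu\theta$ and $\lambda^2\theta^2=\lambda_2\theta^2$, so that $\theta^2=0$. The word null now refers to this class $\theta$.

The map $f$ acts on the set of prime divisors over $X$. Indeed, the valuation $u \mapsto \ord_E(u \circ f)$ equals $e(E) \ord_{f(E)}$ for a unique prime divisor $f(E)$ over $X$ and a positive integer $e(E)$. Let $\delta(E)$ be the degree of the induced map from $E$ to $f(E)$. We have
\[ f_*[E] = \delta(E)\,[f(E)] \, , \qquad \sum_{f(E)=F} e(E)\,\delta(E) = \lambda_2 \]
for all $E$ and $F$. We write $\delta_n(E)$ for the degree of the map from $E$ to $f^n(E)$.

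The $\theta$-degree is defined by a limit, so the projection formula for it needs a proof.

\begin{lem} \label{projection} For all prime divisors $E$ and $F$ over $X$ the equalities
\[ \delta(E) \; \theta \cdot [f(E)] = \lambda \; \theta \cdot [E] \, , \qquad \sum_{f(E)=F} e(E) \; \theta \cdot [E] = \mu \; \theta \cdot [F] \]
hold. In particular $E$ is null if and only if $f(E)$ is null.
\end{lem}
\begin{proof} Let $E$ appear on a model $Z$ and let $f(E)$ appear on a model $Y$. As $f^*\theta_Y$ is nef and Cartier, we have
\[ f^*\theta_Y \cdot E_Z \geq f^*\theta_Y \cdot [E] = \delta(E) \; \theta \cdot f(E)_Y \geq \delta(E) \; \theta \cdot [f(E)] \, . \]
We take the limit over $Y$, using that $f^*\theta_Y \to \lambda\theta$ in $L^2$, and then the infimum over $Z$. This gives
\begin{equation} \label{oneside} \lambda \; \theta \cdot [E] \geq \delta(E) \; \theta \cdot [f(E)] \, . \end{equation}

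Next let $F$ appear on $Y$, and let $g \colon Y' \to Y$ be a lift such that all preimages of $F$ appear on $Y'$. Then
\[ \mu \; \theta \cdot F_Y = \theta \cdot g^*F_Y \geq \sum_{f(E)=F} e(E) \; \theta \cdot [E] \, . \]
Taking the infimum over $Y$ and using (\ref{oneside}), we obtain
\[ \mu \; \theta \cdot [F] \geq \sum_{f(E)=F} e(E) \; \theta \cdot [E] \geq \frac{1}{\lambda} \sum_{f(E)=F} e(E)\,\delta(E) \; \theta \cdot [F] = \mu \; \theta \cdot [F] \, . \]
So equality holds throughout, and hence also in (\ref{oneside}).
\end{proof}

\section{Exceptional divisors of positive degree} \label{sec:finite}

We continue with the notation of the previous section. Let $S$ be the set of prime divisors that are exceptional over $X$ and have positive $\theta$-degree.

\begin{prop} \label{finite} Assume that $\mu \geq 1$ and $\kappa(\theta)=0$. Then $S$ is finite.
\end{prop}

For $E \in S$ put $w(E)=k(E)\; \theta \cdot [E]$. If $\kappa(\theta)=0$, then $\sum_{E \in S} w(E)<\infty$ by (\ref{summable}). The proof of the proposition uses two lemmas. The first gives lower bounds for $w$.

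\begin{lem} \label{weights} Let $E$ be a prime divisor over $X$ of positive $\theta$-degree.
\begin{itemize}
\item[(a)] There is a constant $c>0$ such that $w(f^n(E)) \geq c$ for all $n \geq 0$ with $f^n(E) \in S$.
\item[(b)] If $E$ lies in $S$ and is periodic under $f$, then $w(E) \geq 1/b$.
\end{itemize}
\end{lem}
\begin{proof} (a) Choose an ample effective divisor $D$ on $X$ that contains the center of $E$. Write $E_n=f^n(E)$, assume that $E_n \in S$, and let $Y$ be a model on which $E_n$ appears. The class $M=(f^n_*D)_Y$ is nef. It is represented by the push-forward, under a lift of $f^n$, of the total transform of $D$ on a model where $E$ appears. This total transform contains $E$, so $M-\delta_n(E)\,(E_n)_Y$ is effective.

By Theorem \ref{eigen} we have $M \cdot H \leq c_1\lambda^n$ with $c_1$ independent of $n$. Lemma \ref{izumi} gives $\delta_n(E) \leq c_1 \lambda^n k(E_n)$. By Lemma \ref{projection} we find
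\[ w(E_n) = k(E_n) \, \frac{\lambda^n}{\delta_n(E)} \; \theta \cdot [E] \geq \frac{\theta \cdot [E]}{c_1} \, . \]

(b) Let $Y$ be a model on which $E$ appears, and let $n$ run through the multiples of the period of $E$. Lemma \ref{projection} shows that $\delta_n(E)=\lambda^n$. We push forward the Cartier class $E_Y$. As in (a), the class
\[ \lambda^{-n} (f^n_* E_Y)_Y - E_Y \]
is effective on $Y$. Passing to the limit with Theorem \ref{eigen}, we see that the class $(\theta \cdot E_Y)\,(\theta_*)_Y - E_Y$ is pseudo-effective. As $\theta_*$ is nef, Lemma \ref{izumi} gives $1 \leq k(E)\,(\theta \cdot E_Y)\, b$. Now take the infimum over $Y$.
\end{proof}

\begin{lem} \label{unramified} Assume that $\kappa(\theta)=0$. Then every prime divisor $E$ over $X$ with $e(E)>1$ is null.
\end{lem}
\begin{proof} Let $f(E)$ appear on $Y$, and let $g \colon Y' \to Y$ be a lift such that $E$ appears on $Y'$. We have $K_{Y'}=g^*K_Y+R$, where the ramification divisor $R$ is effective and contains $E$. Since $\theta \cdot K_{Y'} \leq 0$ and $\theta \cdot K_Y=-\tau(Y)$, we obtain
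\[ \theta \cdot [E] \leq \theta \cdot R = \theta \cdot K_{Y'} - \mu \; \theta \cdot K_Y \leq \mu\,\tau(Y) \, . \]
The right hand side tends to zero along the set of models.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}] Let $F \in S$. By Lemma \ref{projection} all iterated preimages of $F$ have positive $\theta$-degree. There are two cases.

Suppose first that some iterated preimage of $F$ appears on $X$. Then $F$ lies in the forward orbit of a curve on $X$ that has positive $\theta$-degree and is contracted to a point by $f$. The map $f$ contracts only finitely many curves. By Lemma \ref{weights}(a) and the summability of $w$, the forward orbit of each of them contains only finitely many elements of $S$. So there are finitely many $F$ of this kind.

Otherwise, all the sets $f^{-n}(F)$ are contained in $S$. Lemmas \ref{projection} and \ref{unramified} give
\[ \sum_{E \in f^{-n}(F)} w(E) \geq \sum_{E \in f^{-n}(F)} \theta \cdot [E] = \mu^n \; \theta \cdot [F] \geq \theta \cdot [F] > 0 \]
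for all $n \geq 0$. As $w$ is summable, the sets $f^{-n}(F)$ cannot be pairwise disjoint. It follows that $F$ is periodic. By Lemma \ref{weights}(b) there are only finitely many such $F$.
\end{proof}

\section{Reduction to curves that converge to the invariant class} \label{sec:reduction}

The arguments in this section are a variant, for curves, of the recursive inequalities of \cite{mw} and \cite{xie}. Let $f$ be any dominant rational self-map of $X$, and let $C$ be a wandering curve. We write
\[ d_n = d_n(C) = f^n_*[C] \cdot H \, , \qquad \eta_n = \frac{f^n_*[C]}{d_n} = \frac{[C_n]}{\deg C_n} \, . \]
For all $n,k \geq 0$ we then have
\begin{equation} \label{ratio} d_{n+k}/d_n = \eta_n \cdot f^{k*}H \, . \end{equation}
For a nef Cartier b-class $\beta$ and an irreducible curve $\Gamma \subset X$ one has $\beta \cdot [\Gamma] \leq \beta \cdot \Gamma_X$. This yields a constant $c_0 \geq 1$ such that
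\begin{equation} \label{upper} d_n \leq c_0\, (f^{n*}H \cdot H) \, , \qquad d_{n+1} \leq c_0\, d_n \end{equation}
for all $n$. In particular $\limsup d_n^{1/n} \leq \lambda$.

\begin{lem} \label{lower} The inequality $\liminf d_n^{1/n} \geq \mu$ holds. In particular $d_n^{1/n} \to \lambda$ if $\lambda_2=\lambda^2$.
\end{lem}
\begin{proof} If $\alpha$ and $\beta$ are nef classes on a surface with $\alpha^2>2\,\alpha \cdot \beta$, then $\alpha-\beta$ is big \cite[Theorem~2.2.15]{la}. Fix $k \geq 1$ and put
\[ t_k = \frac{\lambda_2^k \, H^2}{3\, (f^{k*}H \cdot H)} \, . \]
Then $f^{k*}H-t_kH$ is the class of an effective $\qq$-divisor on some model. For large $n$ the curve $C_n$ is not a component of this divisor, so that $d_{n+k} \geq t_k d_n$ by (\ref{ratio}). Hence $\liminf d_n^{1/n} \geq t_k^{1/k}$, and $t_k^{1/k} \to \mu$ as $k \to \infty$.
\end{proof}

\begin{prop} \label{dichotomy} Assume that $\lambda_2<\lambda^2$ and that $d_n^{1/n}$ does not converge to $\lambda$. Then $\eta_n \to \theta$ and $d_n^{1/n} \to \mu$. Moreover $\mu \geq 1$, and all $C_n$ are null.
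\end{prop}
\begin{proof} Suppose that some cluster point $\eta$ of the sequence $(\eta_n)$ has $\theta \cdot \eta>0$. Put
\[ c=\min\left(\tfrac{1}{2}, \tfrac{1}{3}\, b\; \theta \cdot \eta \right) \, , \qquad \epsilon = c/6 \, , \qquad u_n = d_n/\lambda^n \, . \]
By Theorem \ref{eigen}, for all large $k$ we have
\begin{equation} \label{approx} \left| \lambda^{-k} f^{k*}H \cdot \zeta - b\; \theta \cdot \zeta \right| \leq \epsilon \end{equation}
for all nef b-classes $\zeta$ with $\zeta \cdot H=1$. By Lemma \ref{cluster} this applies to every cluster point of $(\eta_n)$. Fix a large $k$. Using (\ref{approx}) for $k$ and $2k$, together with (\ref{ratio}) and compactness, we obtain
\begin{equation} \label{recursive} |u_{n+2k}-u_{n+k}| \leq 3\epsilon\, u_n \end{equation}
for all large $n$.

Taking $\zeta=\eta$ in (\ref{approx}), we see that $u_{n+k} \geq c\,u_n$ for infinitely many $n$. For such an $n$, if large enough, (\ref{recursive}) gives $u_{n+2k} \geq \frac{1}{2} u_{n+k} \geq c\, u_{n+k}$. By induction we find $u_{n+(j+1)k} \geq \frac{1}{2} u_{n+jk}$ for all $j \geq 1$. The second inequality in (\ref{upper}) takes care of the intermediate indices, and we obtain $\liminf d_n^{1/n} \geq 2^{-1/k}\lambda$. As $k$ is arbitrarily large this gives $d_n^{1/n} \to \lambda$, contrary to our assumption.

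Thus every cluster point is orthogonal to $\theta$. By the Hodge index theorem it equals $\theta$, and so $\eta_n \to \theta$. From (\ref{ratio}) we find
\[ d_{n+1}/d_n \to \theta \cdot f^*H = f_*\theta \cdot H = \mu \, . \]
Hence $d_n^{1/n} \to \mu$, and $\mu \geq 1$ since $d_n \geq 1$. Finally Lemma \ref{projection} gives
\[ \lambda^n \; \theta \cdot [C] = \delta_n(C) \; \theta \cdot [C_n] \leq \delta_n(C) \; \theta_X \cdot C_n = O(d_n) \, . \]
As $\mu<\lambda$ it follows that $C$ is null, and then so are all $C_n$.
\end{proof}

\section{Proof of Theorem \ref{main}} \label{sec:proof}

Assume that $d_n^{1/n}$ does not converge to $\lambda$. By Lemma \ref{lower} we have $\lambda_2<\lambda^2$. By Proposition \ref{dichotomy} the $C_n$ are null curves with $[C_n]/\deg C_n \to \theta$, and $d_n^{1/n} \to \mu \geq 1$. It remains to construct the fibration.

We claim that $\deg C_n$ is bounded. If not, pass to a subsequence along which $\deg C_n \to \infty$. Each $C_n$ is dominated by $C$, so the geometric genus of $C_n$ is bounded. As $\theta^2=0$, Theorem \ref{vojta} gives $\kappa(\theta) \leq 0$. Proposition \ref{infinite} then shows that $\kappa(\theta)=0$ and that the set $S$ is infinite. This contradicts Proposition \ref{finite}, and the claim follows.

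Now pass to a subsequence along which $\deg C_n$ has a constant value $d$. Then $[C_n] \to d\,\theta$, so all the numbers $d\, m_q(\theta)$ are integers. As they are square summable, only finitely many are non-zero. Thus $\theta$ is Cartier, say $\theta \in N(Y)$. The classes of the $C_n$ on $Y$ lie in a lattice, so for large $n$ in our subsequence they are equal to $d\,\theta$. Since $\theta^2=0$, these curves are pairwise disjoint on $Y$.

By a theorem of B.~Totaro \cite[Theorem~2.1]{to}, three or more pairwise disjoint connected effective divisors with proportional classes on a smooth projective variety are rational multiples of fibers of a morphism with connected fibers onto a smooth curve. We obtain such a morphism $\pi \colon Y \to B$, whose fiber class is a positive multiple of $\theta$.

As $f^*\theta \cdot \theta=0$, the map $\pi \circ f$ is constant on the general fiber of $\pi$. Hence $\pi \circ f = h \circ \pi$ for a morphism $h \colon B \to B$. The equality $f^*\theta=\lambda\theta$ shows that $\deg h=\lambda$. Finally $C$ is null and $\theta \in N(Y)$, so $\theta \cdot C_Y=0$. This means that $\pi$ is constant on $C$, and Theorem \ref{main} is proved. \qed

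\begin{proof}[Proof of Corollary \ref{heights}] Write $K=\cc(T)$ with $T$ a smooth projective curve. A point $Q \in X(K)$ is a morphism $T \to X$, and $h_H(Q)=\deg Q^*H$. Assume that no $f^n(P)$ is constant, and let $C$ be the image of $P$. Then the image of $f^n(P)$ is the curve $C_n$. If two of the $C_n$ were equal, the orbit of $P$ would lie in a finite union of curves. So $C$ is wandering. We have $h_H(f^n(P)) = \deg(T \to C)\, d_n(C)$, and Theorem \ref{main} applies.
\end{proof}

\section{Recurrences of order two} \label{sec:rec}

Let $R \in \cc(x,y)$ be a rational function of degree $a \geq 1$ in the variable $x$, and consider the recurrence
\begin{equation} \label{recurrence} z_{n+2} = R(z_n,z_{n+1}) \, . \end{equation}
It corresponds to the map $f(x,y)=(y,R(x,y))$ of $\pp^1 \times \pp^1$, which has $\lambda_2=a$. The number $\log \lambda_1$ is known as the algebraic entropy of (\ref{recurrence}). In practice it is often computed from the degrees of one solution in $\cc(t)$, see for instance \cite{ha}. Theorem \ref{main} says when the choice of this solution is immaterial. The following case is the simplest to state.

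\begin{cor} \label{entropy} Assume that $\lambda_1$ is not an integer dividing $a$. Let $(z_n)$ be a solution of (\ref{recurrence}) in $\cc(t)$. Assume that no two consecutive terms are constant, and that no non-zero polynomial in $\cc[x,y]$ vanishes at all pairs $(z_n,z_{n+1})$. Then the equality
\[ \lim_{n \to \infty} (\deg z_n + \deg z_{n+1})^{1/n} = \lambda_1 \]
holds.
\end{cor}
\begin{proof} Let $C$ be the curve parametrized by $(z_0,z_1)$. The assumptions say that $C$ is wandering. For $H$ of bidegree $(1,1)$, the number $\deg z_n+\deg z_{n+1}$ is a constant multiple of $d_n(C)$. Case (ii) of Theorem \ref{main} is excluded by the assumption on $\lambda_1$.
\end{proof}

As an example, take $R$ of bidegree $(3,1)$. Viewed as functions of the initial values $(x,y)$, the $z_n$ have bidegrees $v_n$ satisfying $v_{n+2} \leq 3v_n+v_{n+1}$. For each $N$, equality for all $n \leq N$ is a Zariski open condition on $R$, and it holds for $R=x^3y$. So for very general $R$ we have
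\[ \lambda_1 = \frac{1+\sqrt{13}}{2} \, , \qquad \lambda_2=3 \, , \]
which lies in the range (\ref{range}). By prescribing finitely many values of the initial functions $z_0$ and $z_1$ one can force cancellation in (\ref{recurrence}) at as many steps as one likes. Corollary \ref{entropy} shows that the rate of growth is nevertheless $(1+\sqrt{13})/2$ for every solution that satisfies its two hypotheses.

\end{document}
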